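\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\CP}{C_{\mathrm{P}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}[1]{\left\lVert #1\right\rVert_{\mathrm{op}}}
\newcommand{\hs}[1]{\left\lVert #1\right\rVert_{\mathrm{HS}}}
\newcommand{\nuc}[1]{\left\lVert #1\right\rVert_{S_1}}
\DeclareMathOperator{\tr}{tr}

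\numberwithin{equation}{section}

\title[The KLS inequality for maps into nonpositively curved spaces]
{A dimension-free Poincar\'e inequality for maps from log-concave measures
into nonpositively curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Kannan--Lov\'asz--Simonovits (KLS) inequality holds, with one
universal constant, for maps into every Hadamard space. In other words, the
nonlinear spectral gap of a log-concave measure with respect to such a space is
always comparable to its classical spectral gap. The same comparison is false for
graphs and for manifolds of non-negative Ricci curvature. More generally, the result
holds for every metric target with a conical midpoint map and non-trivial Enflo
type. The proof averages random translates of the map after a reverse heat flow,
and follows the metric differential through a field of density matrices, to which
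the scalar Poincar\'e inequality applies.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a probability measure with a density on $\R^n$. Its Poincar\'e
constant $\CP(\mu)$ is the least $C$ for which all Lipschitz functions
$f:\R^n\to\R$ obey
\begin{equation}\label{eq:scalar}
 \Var_\mu(f)\le C\,\E_\mu\left[|\nabla f|^2\right].
\end{equation}
This paper is about what becomes of \eqref{eq:scalar} when $f$ takes values in a
metric space $(M,d)$.

Both sides of \eqref{eq:scalar} have standard metric counterparts. By a theorem of
Kirchheim \cite{Kir}, a Lipschitz map $F:\R^n\to M$ has a \emph{metric
differential} at almost every $x$. This is a seminorm $dF_x$ on $\R^n$ with
\begin{equation}\label{eq:md}
 d(F(y),F(z))=dF_x(y-z)+o(|y-x|+|z-x|)\qquad\text{as }y,z\to x.
\end{equation}
Throughout, $X,X'$ are independent with law $\mu$, and $\Gamma$ is an independent
standard Gaussian vector. For a seminorm $\varphi$ on $\R^n$ put
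$\ell(\varphi)=\E[\varphi(\Gamma)^2]^{1/2}$, and define
\[
 \Var_\mu(F)=\frac12\,\E\left[d(F(X),F(X'))^2\right],
 \qquad
 \cE_\mu(F)=\E\left[\ell(dF_X)^2\right].
\]
Up to normalization, $\cE_\mu$ is the Korevaar--Schoen energy \cite{KS}. The
\emph{nonlinear Poincar\'e constant} $\CP(\mu;M)$ is the least $C$ such that
$\Var_\mu(F)\le C\,\cE_\mu(F)$ for all Lipschitz $F:\R^n\to M$. For $M=\R$ this is
$\CP(\mu)$, and $\CP(\mu;M)\ge\CP(\mu)$ as soon as $M$ contains a non-trivial
geodesic.

We consider measures that are log-concave, with density $e^{-V}$ for a convex
$V:\R^n\to\R\cup\{\infty\}$. Such a measure is isotropic when it has mean zero and
covariance $I$. Our principal targets are Hadamard spaces, that is, complete
$\mathrm{CAT}(0)$ spaces. They may be singular, infinite-dimensional, and not
locally compact.

\begin{theorem}\label{thm:main}
There is a universal constant $C>0$ such that
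\[
 \CP(\mu;M)\le C
\]
for every $n\geq 1$, every isotropic log-concave measure $\mu$ on $\R^n$, and every
Hadamard space $M$.
\end{theorem}

The case $M=\R$ is the conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS}. It
was recently proved by Bizeul, Klartag and Lehec \cite{BKL}, by Song and Zhang
\cite{SZ}, and by Balasubramanian and Kasiviswanathan \cite{BK}; see also
E.~Milman's short proof \cite{Mil}. We use that case as a black box. What we prove
is a comparison between $\CP(\mu;M)$ and $\CP(\mu)$.

The problem of deciding when a classical spectral gap forces a spectral gap for maps
into Hadamard spaces goes back to Wang \cite{Wan} and Gromov \cite{Gro1,Gro2}. The
comparison holds, whatever the domain, if $M$ is a manifold or a tree. More
generally, it holds when the tangent cones of $M$ are close to Euclidean in the sense
of Izeki and Nayatani \cite{IN}. For general $M$ it can fail. Kondo \cite{Kon},
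following a suggestion of Gromov, found expander graphs whose spectral gaps with
respect to a suitable Hadamard space tend to zero; see also \cite{MN15}. Curvature
bounds on the domain do not repair this: in Appendix~\ref{app:tori} we check that
the two gaps can differ by a factor of order $n$ for $n$-dimensional flat tori. To
our knowledge, no dimension-free comparison was known for convex bodies or for
log-concave measures.

Our proof needs only two properties of the target.
\begin{itemize}
\item[(A)] $M$ has a \emph{conical midpoint map}: there is $m:M\times M\to M$ with
$m(a,a)=a$ and
\[
 d\big(m(a,b),m(a',b')\big)\le\tfrac12 d(a,a')+\tfrac12 d(b,b').
\]
\item[(B)] $M$ has \emph{Enflo type} $p\in(1,2]$ with constant $\tau$: for all $k$
and all $f:\{-1,1\}^k\to M$,
\[
 \E\left[d(f(\eps),f(-\eps))^p\right]
 \le\tau^p\sum_{j=1}^k\E\left[d(f(\eps),f(\eps^{j}))^p\right].
\]
Here $\eps$ is uniform on the cube and $\eps^j$ is $\eps$ with its $j$th sign
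flipped.
\end{itemize}
Property (A) is a very weak form of nonpositive curvature (compare \cite{DL}), and
it holds in every Busemann space. A Hadamard space satisfies (A) by convexity of its
metric. It satisfies (B) with $p=2$ and $\tau=1$, by the quadrilateral inequality
and Enflo's induction \cite{Enf,Oht}.

\begin{theorem}\label{thm:general}
For all $p\in(1,2]$ and $\tau\ge1$ there is $C(p,\tau)<\infty$ with the following
property. If $M$ satisfies \emph{(A)} and \emph{(B)}, then every log-concave
probability measure $\mu$, in any dimension, satisfies
\[
 \CP(\mu;M)\le C(p,\tau)\,\CP(\mu).
\]
\end{theorem}

Normed spaces always satisfy (A), and for them (B) is equivalent to Rademacher type
$p$ \cite{IVV}. Hypothesis (B) cannot be dropped. Indeed, let $\mu$ be a product of
$n$ exponential laws and let $F$ be the identity map into $\ell_\infty^n$. Then
$\Var_\mu(F)$ has order $\log^2n$, while $\cE_\mu(F)$ has order $\log n$.

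The KLS theorem is often summarized by saying that linear functions are the least
concentrated ones. Theorem~\ref{thm:main} extends this principle to arbitrary norms
on the domain and arbitrary Hadamard targets.

\begin{corollary}\label{cor:linear}
Let $\mu$ be log-concave, let $\|\cdot\|$ be a norm on $\R^n$, and let $F$ be a
$1$-Lipschitz map from $(\R^n,\|\cdot\|)$ to a Hadamard space. Then some
$1$-Lipschitz \emph{linear} map $A:(\R^n,\|\cdot\|)\to\ell_2^n$ satisfies
$\Var_\mu(F)\le C\,\Var_\mu(A)$, with $C$ as in Theorem~\ref{thm:main}.
\end{corollary}

The constants produced by our argument are very large. We do not know whether
$\CP(\mu;M)=\CP(\mu)$ for every Hadamard space with more than one point, nor whether
(A) is needed in Theorem~\ref{thm:general}.

\subsection{Ideas of the proof}\label{sec:ideas}

For the Gaussian measure there is no difficulty. The rotation argument of Maurey and
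Pisier \cite{Pis1} gives a Poincar\'e inequality for every metric target. We
therefore try to build $\mu$ from Gaussian noise, one step at a time.

Suppose that $\CP(\mu)=1$, and fix a large constant $h$. Klartag and Putterman
\cite{KP} showed that reversing the heat flow gives a $1$-Lipschitz map $T$ such
that $T(X+\sqrt h\,\Gamma)$ again has law $\mu$. Given $F$, we draw Gaussian vectors
$a_1,\dots,a_N$ of covariance $hI$, and we let $F_a(x)$ be an iterated midpoint of
the points $F(T(x+a_k))$. The Gaussian inequality shows that the standard deviation
of $F$ exceeds that of $F_a$ by at most a constant multiple of
$\sqrt{h\,\cE_\mu(F)}$. Hence it suffices to show that $F_a$ has, on average, at
most a quarter of the energy of $F$. Two difficulties stand in the way.
\begin{itemize}
\item The map $T$ need not be a strict contraction. If it were, $\mu$ would have
Gaussian tails. It does shrink each \emph{fixed} direction on average, but the
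directions in which $F$ varies can change from point to point.
\item The differentials $dF_x$ at different points are seminorms, and not elements
of a common linear space. They carry no signs, so it is unclear where cancellation
in an average could come from.
\end{itemize}

To overcome both, we attach to $F$ a field of matrices $g(y)$. Its size records how
fast $F$ moves near $T(y)$, and its range records the directions in which $F\circ T$
moves. The field has three properties.
\begin{enumerate}
\item Its mean square is at most $\cE_\mu(F)$.
\item Its mean is small, because $T$ shrinks fixed directions.
\item Up to a small error and a constant factor, the differential of $F_a$ at $x$
is bounded by the \emph{linear} average $\frac1N\sum_kg(x+a_k)$.
\end{enumerate}
Property (3) is where (B) enters. In a space with non-trivial type, many operators
can add up coherently only if they use the same directions of $\R^n$. The entries
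of $g$ are ordinary real functions, so the scalar inequality \eqref{eq:scalar}
shows that the linear average in (3) is close to the mean of $g$. By (2), the energy
drops.

\subsection{Comparison with earlier approaches}

When $M$ is a Hadamard manifold, one composes $F$ with the logarithm map at its
barycenter. This does not increase the energy, and it preserves the mean squared
distance to the barycenter. The problem is thus reduced to Hilbert space
\cite{Wan,IN}. In a singular space the logarithm takes values in a cone, which may
be as complicated as the space itself. The counterexamples mentioned above are
cones.

A second approach is to transport the Gaussian inequality. If $\mu$ is the image of
a Gaussian measure under a smooth $L$-Lipschitz map, then $\CP(\mu;M)\lesssim L^2$.
By Caffarelli's theorem \cite{Caf} this handles strongly log-concave measures. For a
general isotropic log-concave measure, the Brownian transport map of Mikulincer and
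Shenfeld \cite{MS} is Lipschitz in an averaged sense, with bounds that are
polylogarithmic in $n$. No dimension-free Lipschitz bound is possible, because of
exponential tails. We avoid this loss by never estimating an operator norm by
anything better than~$1$.

Several of our tools have precedents. Barycentric averaging as a replacement for
powers of a Markov operator is central to the work of Mendel and Naor \cite{MN13}.
Lemma~\ref{lem:domination} is a weak form of Pisier's factorization theorem for
operators on $C^*$-algebras \cite{Pis2}, and we include a direct proof. Square roots
of matrix fields are also used to separate directions in \cite{Mil}.

\subsection{Statement on the use of artificial intelligence}

This paper, including its proofs, was written by an AI model. It has not been
refereed.

\subsection{Organization}

Section~\ref{sec:main} reduces the results above to an energy estimate,
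Theorem~\ref{thm:contraction}. That estimate is proved in
Section~\ref{sec:contraction}. Appendix~\ref{app:md} records the facts we need about
metric differentials, and Appendix~\ref{app:tori} treats flat tori.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}\label{sec:main}

Fix a space $M$ satisfying (A) and (B). We write $\gamma_s$ for the centered Gaussian
measure with covariance $sI$, and $\|\cdot\|_2$ for the $L^2$ norm of a random
variable. The operator, Hilbert--Schmidt and trace norms of a matrix are denoted by
$\op{\cdot}$, $\hs{\cdot}$ and $\nuc{\cdot}$.

For a seminorm $\varphi$ and an $n\times n$ matrix $B$, we have
\begin{equation}\label{eq:ideal}
 \ell(\varphi\circ B)=\ell\big(\varphi\circ(BB^{\mathsf T})^{1/2}\big),
 \qquad
 \ell(\varphi\circ B)\le\op{B}\,\ell(\varphi).
\end{equation}
The identity holds because the law of $B\Gamma$ depends only on $BB^{\mathsf T}$. The
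inequality holds because $B\mapsto\ell(\varphi\circ B)$ is convex, and every
contraction is a convex combination of orthogonal matrices.

\smallskip
\textbf{A temporary assumption.} Until the approximation step in
Section~\ref{sec:conclusion}, we suppose that
\begin{equation}\label{eq:regular}
 \mu=\mu_0*\gamma_{s_0}\ \text{ for some log-concave $\mu_0$ and some $s_0>0$},
 \qquad \CP(\mu)=1.
\end{equation}
None of the final bounds will involve $s_0$.

\subsection{The transport map}

The construction below is due to Kim and E.~Milman \cite{KM}, and its contraction
property in this setting is due to Klartag and Putterman \cite{KP}. We also need the
averaged bound \eqref{eq:fixed}, so we give the whole argument.

\begin{lemma}\label{lem:transport}
Assume \eqref{eq:regular}. Let $h\ge1$ and $Y=X+\sqrt h\,\Gamma$. There is a smooth
diffeomorphism $T$ of $\R^n$ such that $T(Y)$ has law $\mu$, $\op{DT}\le1$
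everywhere, and
\begin{equation}\label{eq:fixed}
 \E\left[|DT(Y)\theta|^2\right]\le\omega(h)|\theta|^2\quad(\theta\in\R^n),
 \qquad\text{where }\ \omega(h)=\frac{(1+\frac12\log h)^2}{h}.
\end{equation}
\end{lemma}

\begin{proof}
Let $e^{-U_s}$ be the density of $\mu*\gamma_s$. By \eqref{eq:regular}, $U_s(y)$ is
smooth on $[0,\infty)\times\R^n$. It is convex in $y$ by Pr\'ekopa's theorem.
Differentiating the convolution twice gives, for $s>0$,
\begin{equation}\label{eq:hessian}
 I-s\nabla^2U_s(y)=\frac1s\,\Cov\big(X\,\big|\,X+\sqrt s\,\Gamma=y\big).
\end{equation}
The same formula for $\mu_0$ shows that $0\preceq\nabla^2U_s\preceq(s+s_0)^{-1}I$.
Hence the equation
\[
 \partial_sZ_s(y)=\tfrac12\nabla U_s(Z_s(y)),\qquad Z_h(y)=y,
\]
defines smooth diffeomorphisms $Z_s$ for $0\le s\le h$. The heat equation can be
written as
$\partial_se^{-U_s}+\operatorname{div}\big(\frac12e^{-U_s}\nabla U_s\big)=0$. So
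$e^{-U_s(Z_s)}\det DZ_s$ does not depend on $s$, and $Z_s(Y)$ has law $\mu*\gamma_s$.
We take $T=Z_0$.

Fix a unit vector $\theta$, and put $u_s=DZ_s(y)\theta$ and
$H_s=\nabla^2U_s(Z_s(y))$. Then $\partial_su_s=\frac12H_su_s$. Since $H_s\succeq0$,
the length $|u_s|$ is non-decreasing, and
\[
 |DT(y)\theta|=|u_0|\le|u_1|\le|u_h|=1 .
\]

To prove \eqref{eq:fixed}, we compare $u_s$ with $w_s=\sqrt{s/h}\,\theta$. With
$B_s=I-sH_s$,
\[
 \partial_s(u_s-w_s)=\tfrac12H_s(u_s-w_s)-\frac1{2s}B_sw_s,\qquad u_h=w_h.
\]
Using $H_s\succeq0$ once more, we get $\partial_s|u_s-w_s|\ge-|B_sw_s|/(2s)$ for
almost every $s$. Therefore
\begin{equation}\label{eq:duhamel}
 |u_1|\le\frac1{\sqrt h}+\int_1^h\frac{|B_s\theta|}{2\sqrt{sh}}\,ds.
\end{equation}
Now evaluate at $y=Y$. We have $0\preceq B_s\preceq I$. By \eqref{eq:hessian} and the
law of total covariance, $\E[B_s]\preceq\Cov(X)/s$. Moreover $\Cov(X)\preceq I$,
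since $\CP(\mu)=1$. Thus
$\E[|B_s\theta|^2]\le\E[\langle B_s\theta,\theta\rangle]\le1/s$. Taking $L^2$ norms in
\eqref{eq:duhamel} gives \eqref{eq:fixed}.
\end{proof}

\subsection{An energy estimate for averaged maps}

Let $N$ be a power of two. Iterating the midpoint map along a binary tree gives a map
$m_N:M^N\to M$ with
\begin{equation}\label{eq:bary}
 m_N(z,\dots,z)=z,\qquad
 d\big(m_N(z_1,\dots,z_N),m_N(z_1',\dots,z_N')\big)\le\frac1N\sum_{k=1}^Nd(z_k,z_k').
\end{equation}
For a Lipschitz map $F:\R^n\to M$ and $a=(a_1,\dots,a_N)\in(\R^n)^N$, define
\begin{equation}\label{eq:averaged}
 G=F\circ T,\qquad F_a(x)=m_N\big(G(x+a_1),\dots,G(x+a_N)\big).
\end{equation}
Note that $\Lip(F_a)\le\Lip(G)\le\Lip(F)$. The heart of the paper is the following
statement.

\begin{theorem}\label{thm:contraction}
There are $h\ge1$ and a power of two $N$, depending only on $p$ and $\tau$, for which
the following holds. Let $\mu$ satisfy \eqref{eq:regular}, and let $a_1,\dots,a_N$ be
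independent with law $\gamma_h$. Then every Lipschitz map $F:\R^n\to M$ satisfies
\[
 \E_a\left[\cE_\mu(F_a)\right]\le\frac14\,\cE_\mu(F).
\]
\end{theorem}

We take Theorem~\ref{thm:contraction} for granted in the rest of this section.

\subsection{Two auxiliary inequalities}

It is convenient to work with
\[
 D_\mu(F)=\big\|d(F(X),F(X'))\big\|_2=\sqrt{2\Var_\mu(F)}.
\]
The first lemma is the Maurey--Pisier inequality \cite{Pis1}. It holds in every metric
space.

\begin{lemma}\label{lem:gaussian}
For every Lipschitz map $H:\R^n\to M$ and every $s>0$,
\[
 D_{\gamma_s}(H)\le\frac\pi2\sqrt{s\,\cE_{\gamma_s}(H)}.
\]
\end{lemma}

\begin{proof}
By scaling we may take $s=1$. Let $\Gamma'$ be an independent copy of $\Gamma$, and set
$\Gamma_t=\Gamma\cos t+\Gamma'\sin t$. For each $t$, the vectors $\Gamma_t$ and
$\dot\Gamma_t$ are independent standard Gaussians. By Fubini's theorem, almost surely
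$H$ is metrically differentiable at $\Gamma_t$ for almost every $t$. At such $t$ the
Lipschitz curve $t\mapsto H(\Gamma_t)$ has speed $dH_{\Gamma_t}(\dot\Gamma_t)$. Hence
\[
 d(H(\Gamma),H(\Gamma'))\le\int_0^{\pi/2}dH_{\Gamma_t}(\dot\Gamma_t)\,dt .
\]
For each $t$ the integrand has $L^2$ norm $\sqrt{\cE_{\gamma_1}(H)}$.
\end{proof}

The second lemma is purely qualitative. It provides a finite constant, which we will
then improve.

\begin{lemma}\label{lem:apriori}
Assume \eqref{eq:regular} and let $\kappa>0$. There is a finite $Q\geq 0$, depending on
$\mu$ and $\kappa$, such that all Lipschitz maps $F:\R^n\to M$ satisfy
\begin{equation}\label{eq:defective}
 D_\mu(F)\le Q\sqrt{\cE_\mu(F)}+\kappa\,\Lip(F).
\end{equation}
\end{lemma}

\begin{proof}
The densities of $\mu$ and $\gamma_1$ are continuous and positive, so they are
comparable on each ball. Since $\mu$ has a finite second moment, we can choose $R$ with
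$\E[|X-X'|^2\mathbf 1_{\{\max(|X|,|X'|)>R\}}]\le\kappa^2/2$. Together with
Lemma~\ref{lem:gaussian}, this gives a constant $C_1$, independent of $F$, with
\[
 D_\mu(F)^2\le C_1\cE_{\gamma_1}(F)+\tfrac12\kappa^2\Lip(F)^2 .
\]
Since $\ell(dF_x)^2\le n\Lip(F)^2$, for every $r>0$ there is $C_2(r)$ with
\[
 \cE_{\gamma_1}(F)\le C_2(r)\,\cE_\mu(F)+n\,\gamma_1(\{|x|>r\})\Lip(F)^2 .
\]
It remains to choose $r$ so that $C_1n\,\gamma_1(\{|x|>r\})\le\kappa^2/2$.
\end{proof}

\subsection{Completing the argument}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Assume first that \eqref{eq:regular} holds, and take $h$ and $N$ from
Theorem~\ref{thm:contraction}. Fix $\kappa>0$, and let $Q_\kappa<\infty$ be the least
constant in \eqref{eq:defective}. Let $F$ be Lipschitz. Let $a_0,a_0',a_1,\dots,a_N$
have law $\gamma_h$, and be independent of each other and of $X,X'$.

By Lemma~\ref{lem:transport}, $T(X+a_0)$ and $T(X'+a_0')$ are independent with law
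$\mu$. So the triangle inequality gives
\begin{align}
 D_\mu(F)&=\big\|d\big(G(X+a_0),G(X'+a_0')\big)\big\|_2\notag\\
 &\le2\,\big\|d\big(G(X+a_0),F_a(X)\big)\big\|_2
   +\E_a\left[D_\mu(F_a)^2\right]^{1/2}.\label{eq:split}
\end{align}
For the first term, we use \eqref{eq:bary} and then apply Lemma~\ref{lem:gaussian} to
$G(X+\cdot)$, conditionally on $X$. This yields
\[
 \big\|d\big(G(X+a_0),F_a(X)\big)\big\|_2
 \le\big\|d\big(G(X+a_0),G(X+a_1)\big)\big\|_2
 \le\frac\pi2\sqrt{h\,\cE_{\mu*\gamma_h}(G)}.
\]
By the chain rule of Lemma~\ref{lem:md} and by \eqref{eq:ideal}, we have
$\cE_{\mu*\gamma_h}(G)\le\cE_\mu(F)$.

For the second term, we apply \eqref{eq:defective} to each $F_a$ and use
Theorem~\ref{thm:contraction}:
\[
 \E_a\left[D_\mu(F_a)^2\right]^{1/2}
 \le Q_\kappa\,\E_a[\cE_\mu(F_a)]^{1/2}+\kappa\Lip(F)
 \le\frac{Q_\kappa}2\sqrt{\cE_\mu(F)}+\kappa\Lip(F).
\]
Substituting both bounds in \eqref{eq:split}, we see that \eqref{eq:defective} holds
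with $Q=\pi\sqrt h+Q_\kappa/2$. Since $Q_\kappa$ is finite and minimal,
$Q_\kappa\le2\pi\sqrt h$. Letting $\kappa\to0$ gives
\[
 \CP(\mu;M)\le2\pi^2h.
\]

We now remove \eqref{eq:regular}. A dilation multiplies $\CP(\mu;M)$ and $\CP(\mu)$ by
the same factor. So for every log-concave $\mu$, every $s>0$ and every Lipschitz $F$,
\[
 \Var_{\mu*\gamma_s}(F)\le2\pi^2h\,\CP(\mu*\gamma_s)\,\cE_{\mu*\gamma_s}(F)
 \le2\pi^2h\,(\CP(\mu)+s)\,\cE_{\mu*\gamma_s}(F).
\]
The last step is the subadditivity of the scalar Poincar\'e constant under convolution.
Let $s\to0$. The left-hand side tends to $\Var_\mu(F)$, because $F$ is Lipschitz. The
energy tends to $\cE_\mu(F)$, because $\ell(dF_x)$ is bounded and the densities converge
in $L^1$. The theorem follows with $C(p,\tau)=2\pi^2h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The KLS theorem \cite[Theorem~1.1]{BKL} states that $\CP(\mu)$ is bounded by a universal
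constant for all isotropic log-concave $\mu$. Apply Theorem~\ref{thm:general} with $p=2$
and $\tau=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
The statement is invariant under affine changes of coordinates, so let $\mu$ be
isotropic. By Lemma~\ref{lem:md}, for almost every $x$ there is a matrix $A_x$ with
$dF_x(v)=|A_xv|$. Since $F$ is $1$-Lipschitz, $|A_xv|\le\|v\|$. By isotropy,
$\ell(dF_x)^2=\hs{A_x}^2=\Var_\mu(A_x)$. Choose $x$ for which this quantity is at least
its mean $\cE_\mu(F)$, and apply Theorem~\ref{thm:main}.
\end{proof}

\section{Decay of the energy: a proof of the key estimate}\label{sec:contraction}

We say that a seminorm $\varphi$ on a vector space has \emph{type} $(p,b)$ if all finite
families of vectors $v_j$ satisfy
\[
 \E\bigg[\varphi\Big(\sum_j\eps_jv_j\Big)^2\bigg]^{1/2}
 \le b\Big(\sum_j\varphi(v_j)^p\Big)^{1/p}.
\]
By Lemma~\ref{lem:md}, every metric differential of a map into $M$ has type
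$(p,\sqrt2\tau)$. For a linear map $A$ from $\R^n$ to a normed space, we write
$\ell(A)=\E[\|A\Gamma\|^2]^{1/2}$. A \emph{density matrix} is a positive semidefinite
$n\times n$ matrix of trace one.

\subsection{Averages of operators and the proof of Theorem~\ref{thm:contraction}}

The next proposition bounds an average of operators into an unknown normed space by an
average of matrices. It is essential that the $k$th matrix depends only on the upper bound
for the $k$th operator. It depends neither on the ambient space nor on the other
operators.

\begin{proposition}\label{prop:key}
Let $p\in(1,2]$, $b\ge1$ and $\eta\in(0,1)$. There is $K=K(p,b,\eta)$ with the following
property. For every $n$, one can assign to each seminorm $\varphi$ of type $(p,b)$ on
$\R^n$ a density matrix $\sigma_\varphi$, depending on $\varphi$ in a Borel manner, so
that the following holds.

Let $\varphi_1,\dots,\varphi_N$ be such seminorms, and let $J_1,\dots,J_N$ be matrices with
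$\op{J_k}\le1$. Let $E$ be a finite-dimensional normed space of type $(p,b)$, and let
$A_k:\R^n\to E$ be linear maps with $\|A_kv\|\le\varphi_k(J_kv)$ for all $v$. Then
\begin{equation}\label{eq:key}
 \ell\bigg(\frac1N\sum_{k=1}^NA_k\bigg)
 \le\frac{3\eta}N\sum_{k=1}^N\ell(\varphi_k)
 +K\hs{\frac1N\sum_{k=1}^N\ell(\varphi_k)
        \big(J_k^{\mathsf T}\sigma_{\varphi_k}J_k\big)^{1/2}} .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
Take $K$ and $\sigma_\varphi$ from Proposition~\ref{prop:key}, with $b=\sqrt2\tau$ and
$\eta=\frac1{12}$. Then choose $h\ge1$ and a power of two $N$ so large that
\begin{equation}\label{eq:choice}
 K\Big(\omega(h)+\frac1h+\frac1N\Big)^{1/2}\le\frac14 .
\end{equation}
These choices depend only on $p$ and $\tau$. For $y\in\R^n$ put
\[
 \varphi_y=dF_{T(y)},\qquad\alpha(y)=\ell(\varphi_y),\qquad J(y)=DT(y),
\]
and define the matrix field
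\[
 g(y)=\alpha(y)\big(J(y)^{\mathsf T}\sigma_{\varphi_y}J(y)\big)^{1/2}.
\]
The field $g$ is bounded and Borel. Since $\op{J}\le1$, we have $\hs{g}\le\alpha$. So for
$Y=X+\sqrt h\,\Gamma$,
\begin{equation}\label{eq:gsize}
 \E\left[\hs{g(Y)}^2\right]\le\E\left[\alpha(Y)^2\right]=\cE_\mu(F).
\end{equation}

\textbf{Step 1: Bound the differential of $F_a$.}
Consider the Lipschitz map
\[
 \mathbf G:(\R^n)^N\to M,\qquad
 \mathbf G(y_1,\dots,y_N)=m_N\big(G(y_1),\dots,G(y_N)\big).
\]
For almost every $\mathbf y=(y_1,\dots,y_N)$, the map $\mathbf G$ is metrically
differentiable at $\mathbf y$, and $F$ is metrically differentiable at each $T(y_k)$. Fix
such a point. Let $E$ be the normed space obtained from the seminorm
$d\mathbf G_{\mathbf y}$ on $(\R^n)^N$ by dividing out its kernel. It has type $(p,b)$, by
Lemma~\ref{lem:md}.

Let $A_kv\in E$ be the class of $(0,\dots,0,Nv,0,\dots,0)$, with $Nv$ in the $k$th place.
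Varying only $y_k$ and using \eqref{eq:bary}, we find
\[
 \|A_kv\|\le dG_{y_k}(v)=\varphi_{y_k}(J(y_k)v).
\]
Suppose that $\mathbf y=(x+a_1,\dots,x+a_N)$. Then $F_a$ is metrically differentiable at
$x$, and
\[
 d(F_a)_x(v)=d\mathbf G_{\mathbf y}(v,\dots,v)=\Big\|\frac1N\sum_kA_kv\Big\| .
\]
The random vector $(X+a_1,\dots,X+a_N)$ has a density on $(\R^n)^N$. Hence
Proposition~\ref{prop:key} gives, almost surely,
\begin{equation}\label{eq:pointwise}
 \ell\big(d(F_a)_X\big)\le\frac1{4N}\sum_{k=1}^N\alpha(X+a_k)
 +K\hs{\frac1N\sum_{k=1}^Ng(X+a_k)} .
\end{equation}

\textbf{Step 2: Bound the mean of $g$.}
Let $\bar g=\E[g(Y)]$. By polar decomposition, for each $y$ there is an orthogonal matrix
$O$ with $g(y)=\alpha(y)\,O\,\sigma_{\varphi_y}^{1/2}J(y)$. The matrix
$O\sigma_{\varphi_y}^{1/2}$ has Hilbert--Schmidt norm one. Therefore
\[
 \tr\big(g(y)\bar g\big)\le\alpha(y)\hs{J(y)\bar g}.
\]
We take expectations, use the Cauchy--Schwarz inequality, and apply \eqref{eq:fixed} to
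each column of $\bar g$. This gives
$\hs{\bar g}^2\le\sqrt{\cE_\mu(F)\,\omega(h)}\,\hs{\bar g}$, that is,
\begin{equation}\label{eq:gmean}
 \hs{\bar g}^2\le\omega(h)\,\cE_\mu(F).
\end{equation}

\textbf{Step 3: Apply the scalar Poincar\'e inequality.}
Let $g_h(x)=\E[g(x+\sqrt h\,\Gamma)]$. Each entry of $g_h$ is smooth and Lipschitz, with
\[
 \nabla(g_h)_{ij}(x)=\frac1{\sqrt h}\,\E\left[g_{ij}(x+\sqrt h\,\Gamma)\,\Gamma\right].
\]
By Bessel's inequality,
$|\nabla(g_h)_{ij}(x)|^2\le\frac1h\E[g_{ij}(x+\sqrt h\,\Gamma)^2]$. We apply
\eqref{eq:scalar} to each entry, recalling that $\CP(\mu)=1$. Together with
\eqref{eq:gsize}, this gives
\[
 \E\left[\hs{g_h(X)-\bar g}^2\right]\le\frac1h\,\cE_\mu(F).
\]
Conditionally on $X$, the matrices $g(X+a_k)$ are independent with mean $g_h(X)$. So by
\eqref{eq:gsize} and \eqref{eq:gmean},
\[
 \E\left[\hs{\frac1N\sum_{k=1}^Ng(X+a_k)}^2\right]
 \le\E\left[\hs{g_h(X)}^2\right]+\frac{\cE_\mu(F)}N
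 \le\Big(\omega(h)+\frac1h+\frac1N\Big)\cE_\mu(F).
\]
Finally, we take $L^2$ norms in \eqref{eq:pointwise} and use \eqref{eq:choice}:
\[
 \E_a[\cE_\mu(F_a)]^{1/2}\le\frac14\sqrt{\cE_\mu(F)}+\frac14\sqrt{\cE_\mu(F)} .
 \qedhere
\]
\end{proof}

\subsection{Tools for the proof of Proposition~\ref{prop:key}}

\subsubsection{Cotype}
A normed space has \emph{cotype} $(q,c)$ if all finite families $z_j$ satisfy
\[
 \Big(\sum_j\|z_j\|^q\Big)^{1/q}\le c\;\E\bigg[\Big\|\sum_j\eps_jz_j\Big\|^2\bigg]^{1/2}.
\]
We use two classical facts. First, the dual of a space of type $(p,b)$ has cotype
$(\frac p{p-1},b)$. Second, a space of type $(p,b)$ with $p>1$ has cotype $(q,c)$ for some
finite $q$ and $c$ depending only on $p$ and $b$. See \cite{MP}, and \cite{KT} for
explicit constants.

Let $\mathcal L(E)$ be the space of linear maps $\R^n\to E$, with the norm $\ell$.

\begin{lemma}\label{lem:cotype}
There are $2\le q<\infty$ and $c<\infty$, depending only on $p$ and $b$, such that both
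$\mathcal L(E)$ and $\mathcal L(E)^*$ have cotype $(q,c)$ whenever $E$ has type $(p,b)$.
\end{lemma}

\begin{proof}
By the triangle inequality in $L^{2/p}$,
\[
 \E_\eps\bigg[\ell\Big(\sum_j\eps_jA_j\Big)^2\bigg]
 \le b^2\,\E_\Gamma\bigg[\Big(\sum_j\|A_j\Gamma\|^p\Big)^{2/p}\bigg]
 \le b^2\Big(\sum_j\ell(A_j)^p\Big)^{2/p}.
\]
So $\mathcal L(E)$ has type $(p,b)$. Apply the two facts above, and keep the larger
exponent and the larger constant.
\end{proof}

\subsubsection{Domination by a density matrix}
The following lemma says that an operator from matrices to a space of finite cotype is
controlled by a single density matrix.

\begin{lemma}\label{lem:domination}
For $2\le q<\infty$, $c<\infty$ and $\eta\in(0,1)$, there is $K_0=K_0(q,c,\eta)$ with the
following property. Let $Z$ have cotype $(q,c)$, and let $u:\R^{n\times n}\to Z$ be linear
with $\|u(B)\|\le\op{B}$ for all $B$. Then there is a density matrix $\sigma$ such that
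\begin{equation}\label{eq:domination}
 \|u(B)\|\le\eta+K_0\tr(\sigma B)\qquad\text{whenever }0\preceq B\preceq I.
\end{equation}
\end{lemma}

\begin{proof}
Choose an integer $k\geq 1$ with $c\,k^{-1/q}\le\eta/2$, and set $K_0=(4k/\eta)^2$. Every
$B$ with $0\preceq B\preceq I$ is a convex combination of orthogonal projections. So it is
enough to prove \eqref{eq:domination} for projections.

Let $\mathcal P$ be the compact set of orthogonal projections $\Pi$ with
$\|u(\Pi)\|\ge\eta$. If it is empty, any $\sigma$ will do. Otherwise, the minimax theorem
gives
\[
 \delta:=\max_{\sigma}\min_{\Pi\in\mathcal P}\tr(\sigma\Pi)
 =\min_{B\in\operatorname{conv}\mathcal P}\op{B},
\]
where the maximum is over density matrices. We claim that $\delta\ge1/K_0$. Given the
claim, a maximizing $\sigma$ satisfies $\|u(\Pi)\|\le1\le K_0\tr(\sigma\Pi)$ for
$\Pi\in\mathcal P$, and \eqref{eq:domination} is trivial for all other projections.

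To prove the claim, let $\Pi_1,\dots,\Pi_k$ be independent copies of a random element of
$\mathcal P$ that takes finitely many values and has mean at most $\delta I$. Define
\[
 R_1=I,\qquad R_{i+1}=(I-\Pi_i)R_i,\qquad B_i=R_i^{\mathsf T}\Pi_iR_i .
\]
Each $B_i$ is positive semidefinite, and
$B_i=R_i^{\mathsf T}R_i-R_{i+1}^{\mathsf T}R_{i+1}$. Thus $\sum_iB_i\preceq I$, and
$\op{\sum_i\eps_iB_i}\le1$ for all signs. H\"older's inequality and the cotype assumption
now give
\begin{equation}\label{eq:upper}
 \frac1k\sum_{i=1}^k\|u(B_i)\|\le c\,k^{-1/q}\le\frac\eta2 .
\end{equation}

Next we bound $\|u(B_i)\|$ from below. Composing $u$ with a norming functional of
$u(\Pi_i)$, we obtain a matrix $\Phi_i$, depending only on $\Pi_i$, such that
\[
 \nuc{\Phi_i}\le1,\qquad\tr(\Phi_i\Pi_i)\ge\eta,\qquad
 \tr(\Phi_iB)\le\|u(B)\|\ \text{ for all }B.
\]
From $\Pi_i-B_i=(I-R_i)^{\mathsf T}\Pi_i+R_i^{\mathsf T}\Pi_i(I-R_i)$ we get
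\[
 \|u(B_i)\|\ge\tr(\Phi_iB_i)
 \ge\eta-\nuc{(I-R_i)\Phi_i^{\mathsf T}}-\nuc{(I-R_i)\Phi_i}.
\]
We also have the telescoping identity
\[
 I-R_i=\sum_{j<i}(I-\Pi_{i-1})\cdots(I-\Pi_{j+1})\,\Pi_j .
\]
Consequently,
\[
 \|u(B_i)\|\ge\eta-\sum_{j<i}\Big(\nuc{\Pi_j\Phi_i^{\mathsf T}}+\nuc{\Pi_j\Phi_i}\Big).
\]
For a fixed unit vector $v$, we have
$\E[|\Pi_jv|]\le\E[\langle\Pi_jv,v\rangle]^{1/2}\le\sqrt\delta$. The singular value
decomposition then gives $\E[\nuc{\Pi_j\Phi}]\le\sqrt\delta$ for each fixed $\Phi$ with
$\nuc{\Phi}\le1$. Since $\Phi_i$ is independent of $\Pi_j$ for $j<i$, we obtain
\[
 \E\left[\|u(B_i)\|\right]\ge\eta-2k\sqrt\delta .
\]
Comparing with \eqref{eq:upper} gives $\sqrt\delta\ge\eta/(4k)$, which is the claim.
\end{proof}

\subsubsection{Separating two positive matrices}
The last tool is a standard consequence of the Powers--St{\o}rmer inequality \cite{PS}.
That inequality states that $\hs{\rho^{1/2}-\sigma^{1/2}}^2\le\nuc{\rho-\sigma}$ for all
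positive semidefinite matrices $\rho$ and $\sigma$.

\begin{lemma}\label{lem:separation}
For positive semidefinite $\rho$ and $\sigma$, there is an orthogonal projection $\Pi$ with
\[
 \tr\big(\rho(I-\Pi)\big)+\tr(\sigma\Pi)\le\tr\big(\rho^{1/2}\sigma^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $\Pi$ project onto the positive spectral subspace of $\rho-\sigma$. The left-hand side
then equals $\frac12\big(\tr\rho+\tr\sigma-\nuc{\rho-\sigma}\big)$. The right-hand side
equals $\frac12\big(\tr\rho+\tr\sigma-\hs{\rho^{1/2}-\sigma^{1/2}}^2\big)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

\begin{proof}
Take $q$ and $c$ from Lemma~\ref{lem:cotype}, and $K_0=K_0(q,c,\eta)$ from
Lemma~\ref{lem:domination}. We apply the domination lemma twice: to each seminorm, and then
to a functional that norms the average.

\textbf{Step 1: Choose the matrices $\sigma_\varphi$.}
Let $\varphi\ne0$ have type $(p,b)$, and let $\iota$ be the quotient map from $\R^n$ onto
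the normed space $E_\varphi=\R^n/\ker\varphi$. By \eqref{eq:ideal}, the map
$B\mapsto\iota B/\ell(\varphi)\in\mathcal L(E_\varphi)$ satisfies the hypothesis of
Lemma~\ref{lem:domination}. So some density matrix $\sigma$ satisfies
\begin{equation}\label{eq:primal}
 \ell(\varphi\circ B)\le\ell(\varphi)\big(\eta+K_0\tr(\sigma B)\big)
 \qquad(0\preceq B\preceq I).
\end{equation}
For $\varphi=0$, every $\sigma$ does.

The seminorms of type $(p,b)$ form a Polish space under uniform convergence on the unit
sphere. The pairs $(\varphi,\sigma)$ satisfying \eqref{eq:primal} form a closed set with
non-empty compact sections. Such a set has a Borel selection \cite[Theorem~18.18]{Kec},
which we call $\varphi\mapsto\sigma_\varphi$.

Now let $\varphi_k,J_k,E,A_k$ be as in the statement, and abbreviate
\[
 \alpha_k=\ell(\varphi_k),\qquad\sigma_k=J_k^{\mathsf T}\sigma_{\varphi_k}J_k.
\]
By \eqref{eq:ideal}, $\ell(A_k)\le\alpha_k$. For an orthogonal projection $\Pi$, put
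$B=(J_k\Pi J_k^{\mathsf T})^{1/2}$. Then $0\preceq B\preceq I$, and
$\ell(A_k\Pi)\le\ell(\varphi_k\circ J_k\Pi)=\ell(\varphi_k\circ B)$. Moreover,
$\tr(\sigma_{\varphi_k}B)^2\le\tr(\sigma_{\varphi_k}B^2)=\tr(\sigma_k\Pi)$. Thus
\eqref{eq:primal} gives
\begin{equation}\label{eq:primal2}
 \ell(A_k\Pi)\le\alpha_k\Big(\eta+K_0\sqrt{\tr(\sigma_k\Pi)}\Big).
\end{equation}

\textbf{Step 2: Dominate a norming functional.}
Let $\bar A=\frac1N\sum_kA_k$. Choose $\Lambda\in\mathcal L(E)^*$ of norm at most one with
$\Lambda(\bar A)=\ell(\bar A)$. For a matrix $B$, let $u(B)\in\mathcal L(E)^*$ be the
functional $A\mapsto\Lambda(AB)$. By \eqref{eq:ideal}, $\|u(B)\|\le\op{B}$. So
Lemma~\ref{lem:domination} provides a density matrix $\rho$ with
\begin{equation}\label{eq:dual}
 |\Lambda(AB)|\le\ell(A)\big(\eta+K_0\tr(\rho B)\big)
 \qquad(A\in\mathcal L(E),\ 0\preceq B\preceq I).
\end{equation}

\textbf{Step 3: Split each operator in two.}
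Put $t_k=\tr(\rho^{1/2}\sigma_k^{1/2})\ge0$. By Lemma~\ref{lem:separation}, there is a
projection $\Pi_k$ for which both $\tr(\sigma_k\Pi_k)$ and $\tr(\rho(I-\Pi_k))$ are at most
$t_k$. Using \eqref{eq:primal2} on the range of $\Pi_k$ and \eqref{eq:dual} on its
complement, we get
\[
 \Lambda(A_k)=\Lambda(A_k\Pi_k)+\Lambda\big(A_k(I-\Pi_k)\big)
 \le\alpha_k\big(2\eta+K_0\sqrt{t_k}+K_0t_k\big)
 \le\alpha_k(3\eta+Kt_k),
\]
where $K=K_0+K_0^2/(4\eta)$. Averaging over $k$ gives
\[
 \ell(\bar A)\le\frac{3\eta}N\sum_{k=1}^N\alpha_k
 +K\tr\bigg(\rho^{1/2}\cdot\frac1N\sum_{k=1}^N\alpha_k\sigma_k^{1/2}\bigg).
\]
Since $\hs{\rho^{1/2}}=1$, the Cauchy--Schwarz inequality yields \eqref{eq:key}.
\end{proof}

\appendix

\section{Metric differentials}\label{app:md}

Kirchheim's theorem \cite[Theorem~2]{Kir} states that a Lipschitz map from a Euclidean
space to any metric space satisfies \eqref{eq:md} almost everywhere. On a Borel set of full
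measure, $dF_x(v)$ is the limit as $j\to\infty$ of the continuous functions
$j\,d(F(x+v/j),F(x))$. If we set $dF_x=0$ off that set, then $x\mapsto dF_x$ is a Borel map
into the space of seminorms. This is the version used in the definition of $g$.

\begin{lemma}\label{lem:md}
Suppose that $F:\R^n\to M$ satisfies \eqref{eq:md} at the point $x$.
\begin{enumerate}
\item If $S:\R^k\to\R^n$ is $C^1$ and $S(y)=x$, then $F\circ S$ is metrically differentiable
at $y$, and $d(F\circ S)_y=dF_x\circ DS(y)$.
\item If $M$ satisfies \emph{(B)}, then $dF_x$ has type $(p,\sqrt2\tau)$.
\item If $M$ is a Hadamard space, then $dF_x(v)=|Av|$ for some $n\times n$ matrix $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows by inserting the first-order expansion of $S$ into \eqref{eq:md}.

For the second, write $\varphi=dF_x$ and fix $v_1,\dots,v_k$. Apply (B) to
$f(\eps)=F\big(x+t\sum_j\eps_jv_j\big)$, divide by $(2t)^p$, and let $t\downarrow0$. By
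\eqref{eq:md},
\begin{equation}\label{eq:blowup}
 \E\bigg[\varphi\Big(\sum_j\eps_jv_j\Big)^p\bigg]\le\tau^p\sum_j\varphi(v_j)^p .
\end{equation}
By the Khintchine--Kahane inequality \cite{LO}, the $L^2$ norm of
$\varphi(\sum_j\eps_jv_j)$ is at most $\sqrt2$ times its $L^1$ norm. The second item follows.

For the third, \eqref{eq:blowup} with $p=k=2$ and $\tau=1$ reads
\[
 \varphi(v+w)^2+\varphi(v-w)^2\le2\varphi(v)^2+2\varphi(w)^2.
\]
Replacing $(v,w)$ by $(v+w,v-w)$ gives the reverse inequality. So $\varphi$ satisfies the
parallelogram law, and $\varphi^2$ is a quadratic form.
\end{proof}

\section{Flat tori}\label{app:tori}

Many results on log-concave measures extend to manifolds of non-negative Ricci curvature.
Theorem~\ref{thm:general} does not. The example below combines the cone construction of
\cite{Gro2,Kon} with flat tori of the kind that Khot and Naor \cite{KN} used as obstructions
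to Euclidean embeddings. The definitions of the introduction make sense on a Riemannian
manifold, with $\Gamma$ a standard Gaussian vector in the tangent space.

\begin{proposition}
There is a universal $c>0$ with the following property. For every $n$, there are a flat
$n$-dimensional torus, with normalized volume $\nu$, and a Hadamard space $M$ such that
$\CP(\nu;M)\ge c\,n\,\CP(\nu)$.
\end{proposition}

\begin{proof}
By the Conway--Thompson theorem \cite[Chapter~II, Theorem~9.5]{MH}, there is a self-dual
lattice $L\subset\R^n$ whose shortest non-zero vector has length $\lambda\ge c_0\sqrt n$. Let
$\mathbb T=\R^n/\frac{2\pi}\lambda L$. The dual of $\frac{2\pi}\lambda L$ has shortest length
$\lambda^2/(2\pi)$. So the first non-zero eigenvalue of the Laplacian on $\mathbb T$ is
$\lambda^4$, and $\CP(\nu)\le c_0^{-4}n^{-2}$.

The torus $\mathbb T$ is compact and flat, and it has no closed geodesic shorter than $2\pi$.
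It is therefore $\mathrm{CAT}(1)$ \cite[Proposition~II.4.16]{BH}. By Berestovskii's theorem
\cite[Theorem~II.3.14]{BH}, the Euclidean cone $M$ over $\mathbb T$ is a Hadamard space. Let
$F:\mathbb T\to M$ be the inclusion at radius one, so that
\[
 d(F(x),F(y))=2\sin\Big(\tfrac12\min\{d_{\mathbb T}(x,y),\pi\}\Big).
\]
Then $dF_x$ is the Euclidean norm, and $\cE_\nu(F)=n$. Open balls of radius $\pi$ in
$\mathbb T$ have Euclidean volume, so a ball of radius $\pi/2$ has measure at most $2^{-n}$.
Thus two independent points are mapped to points at distance at least $\sqrt2$ with
probability at least $\frac12$. This gives $\Var_\nu(F)\ge\frac12$, and hence
$\CP(\nu;M)\ge\frac1{2n}$.
\end{proof}

\end{document}
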